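\documentclass[12pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\begin{document}

\title{Poisson Hypothesis for Infinite Jackson Networks. Stationary States and Relaxation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the stationary states of Jackson networks (attractive zero-range processes) on an arbitrary countable graph. If the service rates have uniformly bounded increments and the routing has no positive recurrent class, then every stationary state with finite mean flows is a mixture of product states. For networks of bounded capacity we deduce that every initial state is close to such a mixture at most times, with a relaxation time independent of the size of the network. On $\Z^{d}$, in every dimension and with any drift, every translation-ergodic initial state of finite density converges to the product state of that density.

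MSC-class: 60K35 (Primary), 60K25, 82C20 (Secondary)
\end{abstract}

\section{Introduction}

The Poisson Hypothesis (PH) predicts that the nodes of a large network end up behaving as independent queues with Poisson inputs, and that the time this takes does not grow with the network. Rybko and Shlosman proved it for closed networks on the complete graph \cite{RS1}; see also \cite{PRSV}. In \cite{RS2} they showed that it can fail: from some initial states the limiting system wanders forever along its line of equilibria. Networks with several classes of customers can even oscillate \cite{RSV}.

All these results concern the mean-field limit, where the independence of the nodes is produced by the limit itself. Here we ask whether the dynamics produces independence on a fixed infinite graph, such as $\Z^{3}$, where neighboring queues interact strongly. Exact independence cannot be expected there for general service times, so the natural setting is that of Jackson networks, with exponential service. In statistical mechanics they are known as zero-range processes \cite{Sp}. Every subcritical solution of the linear traffic equation gives a stationary product state. An infinite network, however, can be fed from infinity, and there is no obvious reason for that flow to be Poissonian. So there could be further, correlated, phases.

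We prove that there are none, whatever the graph. Thus a phase transition in such a network is nothing more than non-uniqueness in the traffic equation. We then prove relaxation: at most times for arbitrary initial states, and in full for translation-ergodic states on $\Z^{d}$.

The classification problem is an old one. Andjel \cite{A} solved it for recurrent routing, for nearest-neighbor routing on $\Z$ with bounded rates, and within the class of translation-invariant states on $\Z^{d}$. Kelbert, Kontsevich and Rybko \cite{KKR} gave conditions for existence and uniqueness on countable graphs, which were carried over to mean-field limits with general service times in \cite{RS3}. Sethuraman \cite{Se} proved in great generality that the product states are extremal, which leaves open whether other extremal states exist. Independent customers were treated by Liggett \cite{L2}, and queues in series by Anantharam \cite{An} and in \cite{AFGL}. The closest convergence theorems are one-dimensional: that of Mountford and Prabhakar \cite{MP} for queues in series, and that of Bahadoran and Mountford \cite{BM} for the exclusion process. To our knowledge, the classification was open even for single servers on $\Z^{3}$ with simple random walk routing, and the convergence was open for routing with a drift in dimensions $d\geq2$.

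The mechanism is the following. Look at the network at a moment when a customer leaves the node $x$, and do not count that customer. In a product state what one sees is the same state again. This is the arrival theorem \cite{SM}, and it characterizes product states, as Mecke's identity \cite{Me} characterizes Poisson processes. For an arbitrary state we express what the departing customer sees as an average over a walk which runs backward in time, against the routing. This is a counterpart, for the whole network, of the self-averaging relation found in \cite{RS1} for one server. Each step of the walk acts on the averaging weights as a low-pass filter in time. The filter is random and we know almost nothing about it, but it always destroys a part of the total variation of a signal, unless that signal is already slow. So the weights flatten out. Consequently the state seen by the departing customer is itself stationary. It differs from the original state by one customer, who eventually wanders away, and so the two states coincide.

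The flattening is in the spirit of the zero-two law \cite{OS}. The couplings we use are those of \cite{L1,A}. The new ingredient is the estimate of Lemma \ref{flat}, which does not depend on the size or the geometry of the network.

Section 2 defines the networks, and Section 3 their product states. Section 4 states the results, and its three subsections prove the classification. Sections 5 and 6 prove the two relaxation theorems. The Appendices contain a routine verification and two examples which show the limits of the results.

\textbf{Dynamical systems aspect.} In \cite{RS2} a trajectory approaches a line $\ell$ of fixed points without converging to any of them. For networks of bounded capacity our results say that, up to a set of times of density zero, nothing worse can happen. The evolution acts on the compact space of states, $\ell$ is the set of mixtures of product states, and every invariant measure of this dynamical system is carried by $\ell$. In particular, there are no periodic orbits other than fixed points. Eternal transience does occur on the lattice, but not for translation-ergodic initial states of finite density.

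\section{Model description}

Let $V$ be a countable set of nodes. Customers come to $x\in V$ from the outside in a Poisson flow of rate $v_{x}\in[0,\infty)$. When there are $n$ customers at $x$, services there are completed at rate $g_{x}(n)$. The served customer goes to $y$ with probability $p_{xy}$, and leaves the network with the remaining probability. The matrix $P=(p_{xy})$ is substochastic, with $p_{xx}=0$. We always assume that
\begin{equation}
g_{x}(0)=0<g_{x}(1),\qquad 0\leq g_{x}(n+1)-g_{x}(n)\leq1.\label{g}
\end{equation}
The bound $1$ only fixes the unit of time. A node with any number of exponential servers of rate at most $1$ satisfies (\ref{g}). The \textit{capacity} of $x$ is $g_{x}(\infty)=\lim_{n}g_{x}(n)\leq\infty$.

Put $\Omega=\{0,1,\dots\}^{V}$ and $\bar{\Omega}=\{0,1,\dots,\infty\}^{V}$, with the product topology and the coordinatewise order. Let $e_{x}$ be the configuration with a single customer, at $x$. For a configuration $\eta$ we write
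\[
g_{x}(\eta)=g_{x}(\eta(x)),\qquad D_{x}(\eta)=g_{x}(\eta+e_{x})-g_{x}(\eta),
\]
\[
I_{x}(\eta)=v_{x}+\sum_{y}g_{y}(\eta)p_{yx}.
\]
Thus $0\leq D_{x}\leq1$, and $I_{x}$ is the rate of the inflow to $x$.

\textbf{A. Finite networks.} Attach to each node $x$, independently, its flow of external arrivals and a unit Poisson process of points $(t,u)\in(0,\infty)^{2}$. Each point is marked by a destination, drawn according to $P$. The point sends one customer from $x$ to that destination if $u\leq g_{x}(\eta_{t-})$. For a finite $\Lambda\subset V$ we get a process $\eta_{t}^{\Lambda}$ by using only the nodes of $\Lambda$ and discarding the customers sent elsewhere. Since the $g_{x}$ are non-decreasing, $\eta_{t}^{\Lambda}$ is non-decreasing in $\Lambda$ and in the initial configuration.

\textbf{B. The infinite network.} Given $\eta_{0}\in\bar{\Omega}$, take finite sets $\Lambda\uparrow V$ and finite initial configurations on them which increase to $\eta_{0}$, and put $\eta_{t}=\lim\eta_{t}^{\Lambda}$. By monotonicity the limit does not depend on these choices. Applying this remark at an intermediate moment, we see that $\eta_{t}$ is a Markov process on $\bar{\Omega}$. We denote its semigroup by $S_{t}$, and that of $\eta_{t}^{\Lambda}$ by $S_{t}^{\Lambda}$. If $\eta_{0}\in\Omega$, we always start $\eta^{\Lambda}$ from the restriction of $\eta_{0}$.

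A \textit{stationary state} is a probability measure $\mu$ on $\Omega$ with $\mu S_{t}=\mu$ for all $t$. It has \textit{finite flows} if $\mu(g_{x})<\infty$ for every $x$. No uniformity in $x$ is required, and the condition is automatic when every node has finite capacity.

\textbf{C. An extra customer.} In a finite network let $\eta_{t}'$ and $\eta_{t}$ start from $\xi$ and $\xi+e_{x}$ and use the same Poisson points. They differ by one customer, until that customer leaves the network. Given the trajectory $\eta'$, the extra customer is served at $y$ with rate $D_{y}(\eta_{t}')$ and is routed by $P$. So the conditional probability $r_{t}(x,y)$ of finding it at $y$ satisfies
\begin{equation}
\partial_{t}r_{t}(x,y)=\sum_{w}r_{t}(x,w)D_{w}(\eta_{t}')(p_{wy}-\delta_{wy}),\qquad r_{0}(x,y)=\delta_{xy}.\label{r}
\end{equation}
Since $D_{y}\leq1$, its motion can be generated from a $P$-chain by thinning an independent Poisson clock of rate one. Without thinning, the mean number of services at $y$ up to time $T$ would be at most $\int_{0}^{T}q_{t}(x,y)\,dt$, where $q_{t}=e^{t(P-\mathrm{Id})}$ is computed on the whole of $V$. Thinning can only lower this number, so
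\begin{equation}
\int_{0}^{T}\E\left[g_{y}(\eta_{t})-g_{y}(\eta_{t}')\right]dt\leq\int_{0}^{T}q_{t}(x,y)\,dt.\label{extra}
\end{equation}

\textbf{Balance property.} Stationarity has the following familiar consequence.

\begin{lemma}
\label{balance}Let $\mu$ be a stationary state with finite flows $\lambda_{x}=\mu(g_{x})$. Then for all $x$ and $n\geq0$
\begin{equation}
g_{x}(n+1)\,\mu\{\eta(x)=n+1\}=\int_{\{\eta(x)=n\}}I_{x}\,d\mu,\label{bal}
\end{equation}
and $\lambda$ solves the traffic equation
\begin{equation}
\lambda_{x}=v_{x}+\sum_{y}\lambda_{y}p_{yx}.\label{traffic}
\end{equation}
\end{lemma}

\begin{proof}
Start from $\mu$. For $\Lambda\ni x$ the increment of $\Pr\{\eta_{t}^{\Lambda}(x)>n\}$ between $t=0$ and $t=1$ equals
\[
\int_{0}^{1}\E\left[I_{x}(\eta_{t}^{\Lambda})\mathbf{1}\{\eta_{t}^{\Lambda}(x)=n\}-g_{x}(n+1)\mathbf{1}\{\eta_{t}^{\Lambda}(x)=n+1\}\right]dt,
\]
and it tends to zero as $\Lambda\uparrow V$. Fatou's lemma gives (\ref{bal}) with the sign $\geq$. Summing over $n$, we find that $\mu(I_{x})\leq\lambda_{x}<\infty$. Since $I_{x}(\eta_{t}^{\Lambda})\leq I_{x}(\eta_{t})$, dominated convergence now gives (\ref{bal}). Its sum over $n$ is (\ref{traffic}).
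\end{proof}

\section{The product states}

Call $\lambda\in[0,\infty)^{V}$ \textit{admissible} if it solves (\ref{traffic}) and $\lambda_{x}<g_{x}(\infty)$ for all $x$. Let $\nu_{\lambda}$ be the product measure with the marginals
\begin{equation}
\nu_{\lambda}\{\eta(x)=n\}=\frac{1}{Z_{x}}\,\frac{\lambda_{x}^{n}}{g_{x}(1)\cdots g_{x}(n)}.\label{nu}
\end{equation}
These weights are summable exactly when $\lambda_{x}<g_{x}(\infty)$, and they describe the equilibrium of the node $x$ under a Poisson input of rate $\lambda_{x}$. The state $\nu_{\lambda}$ is stationary. This is well known \cite{J,A,KKR}, and Appendix I checks it in our generality.

Define the operators
\[
A_{x}F(\eta)=g_{x}(\eta)F(\eta-e_{x}),
\]
the right-hand side being zero when $\eta(x)=0$. For a state $\mu$ define the measure $\mu^{x}$ by $\mu^{x}(F)=\mu(A_{x}F)$. Its mass is $\mu(g_{x})$, and after normalization it is the state left behind by a customer departing from $x$. For $\lambda\in[0,\infty)^{V}$ and a probability measure $\mu$ on $\Omega$ we have
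\begin{equation}
\mu^{x}=\lambda_{x}\mu\ \text{ for all }x\quad\Longleftrightarrow\quad\mu\text{ is the product measure (\ref{nu}).}\label{mecke}
\end{equation}
Indeed, the left-hand side says that every finite-dimensional marginal satisfies the recursion $g_{x}(\xi+e_{x})\mu(\xi+e_{x})=\lambda_{x}\mu(\xi)$. In particular, it forces $\lambda_{x}<g_{x}(\infty)$.

By a \textit{lattice network} we mean the case $V=\Z^{d}$, $v=0$, $g_{x}=g$, $p_{xy}=p(y-x)$, where $p$ is a probability distribution whose support generates the group $\Z^{d}$. No symmetry or moment condition is imposed on $p$. Here every constant $c\in[0,g(\infty))$ is admissible, and we write $\nu_{c}$ for its state. As $c\uparrow g(\infty)$, each ratio $c/g(n+1)$ of consecutive weights has a limit which is at least $1$. Hence $\eta(0)\rightarrow\infty$ in $\nu_{c}$-probability. The density $\nu_{c}(\eta(0))$ therefore increases continuously from $0$ to $\infty$. We denote by $c(\rho)$ the value of $c$ at which it equals $\rho$.

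\section{The main results}

We will assume that $P$ has no positive recurrent class. Equivalently,
\begin{equation}
q_{t}(x,y)\rightarrow0\quad\text{as }t\rightarrow\infty,\text{ for all }x,y.\label{null}
\end{equation}
This holds for every transient routing and for every lattice network. It excludes, for example, a finite closed subnetwork, whose fixed number of customers prevents independence.

\begin{theorem}
\label{main}Assume (\ref{g}) and (\ref{null}). Then every stationary state with finite flows has the form
\[
\mu=\int\nu_{\lambda}\,\pi(d\lambda)
\]
for a unique probability measure $\pi$ on the set of admissible $\lambda$. Each $\nu_{\lambda}$ is an extremal stationary state. If every node has finite capacity, these mixtures are all the stationary states.
\end{theorem}

By the Choquet--Deny theorem \cite{CD}, the non-negative solutions of (\ref{traffic}) for a lattice network are the mixtures of the functions $e^{\theta\cdot x}$ with $\sum_{z}p(z)e^{-\theta\cdot z}=1$, and the bounded solutions are constant. If $p$ has mean zero, then $\theta=0$ by Jensen's inequality. So we obtain the following.

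\begin{corollary}
For a lattice network with bounded $g$, every stationary state is a mixture of the states $\nu_{c}$. In particular, it is translation-invariant. For unbounded $g$ the same is true of the stationary states with finite flows, provided $p$ has mean zero.
\end{corollary}

We turn to relaxation. The network has \textit{bounded capacity} if
\begin{equation}
g_{x}(\infty)<\infty\text{ for all }x,\qquad b=\sup_{x}\sum_{y}g_{y}(\infty)p_{yx}<\infty.\label{cap}
\end{equation}
From an arbitrary initial state some queues may grow without bound, so we allow saturated nodes. Let $0\leq\lambda_{x}\leq g_{x}(\infty)$, and let (\ref{traffic}) hold at every $x$ where $\lambda_{x}<g_{x}(\infty)$. Define $\nu_{\lambda}$ by (\ref{nu}) at these nodes, and by $\eta(x)=\infty$ at the others. Denote by $\ell$ the set of all mixtures of such states. Let $\mathrm{dist}$ be a metric for the weak topology on the probability measures on $\bar{\Omega}$.

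Networks $\mathcal{N}_{j}$ on sets $V_{j}\uparrow V$ \textit{converge locally} to our network $\mathcal{N}$ if for every $x$ the following data are the same in $\mathcal{N}_{j}$ and $\mathcal{N}$ once $j$ is large: $v_{x}$, $g_{x}$, all the $p_{yx}$, and all the $g_{y}$ with $p_{yx}>0$. Configurations on $V_{j}$ are extended by zero. Examples are the constant sequence $\mathcal{N}_{j}=\mathcal{N}$, and growing tori with a routing of finite range.

\begin{theorem}
\label{most}Let $\mathcal{N}$ satisfy (\ref{g}), (\ref{null}) and (\ref{cap}). Let networks $\mathcal{N}_{j}$, with semigroups $S_{t}^{j}$, converge locally to $\mathcal{N}$. Then for any initial states $\mu_{j}$ and any $T_{j}\rightarrow\infty$
\[
\frac{1}{T_{j}}\int_{0}^{T_{j}}\mathrm{dist}\left(\mu_{j}S_{t}^{j},\ell\right)dt\rightarrow0.
\]
\end{theorem}

No relation between $T_{j}$ and the size of $\mathcal{N}_{j}$ is needed, so the relaxation time is uniform in the size and in the initial state. On the lattice we can identify the limit and dispense with the time average.

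\begin{theorem}
\label{full}Consider a lattice network satisfying (\ref{g}). Let $\mu$ be translation-invariant and ergodic under translations, with density $\rho=\mu(\eta(0))<\infty$. Then $\mu S_{t}\rightarrow\nu_{c(\rho)}$ weakly as $t\rightarrow\infty$.
\end{theorem}

All three theorems come from one estimate for finite networks. In the next two subsections the finite set $\Lambda$ is fixed and is dropped from the notation $\eta_{t}^{\Lambda}$, $S_{t}^{\Lambda}$. It is convenient to treat the outside as one more node $o$. We put $\Lambda^{\ast}=\Lambda\cup\{o\}$ and
\[
p_{ox}=v_{x},\quad p_{xo}=p_{oo}=0,\quad g_{o}=1,\quad D_{o}=0,\quad A_{o}=\mathrm{Id},\quad\mu^{o}=\mu.
\]

\subsection{The first step: self-averaging}

Let $\nabla_{z}F(\eta)=F(\eta+e_{z})-F(\eta)$ for $z\in\Lambda$. The generator of the finite network is
\[
L=\sum_{y\in\Lambda^{\ast}}A_{y}J_{y},\qquad J_{y}=\sum_{z\in\Lambda}(p_{yz}-\delta_{yz})\nabla_{z}.
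\]
The operators $A_{x}$ commute with each other, and $\nabla_{z}A_{x}-A_{x}\nabla_{z}=\delta_{xz}D_{x}$, where $D_{x}$ acts by multiplication. Therefore
\begin{equation}
LA_{x}=A_{x}L+\sum_{y\in\Lambda^{\ast}}(p_{yx}-\delta_{yx})A_{y}D_{x},\qquad x\in\Lambda^{\ast}.\label{comm}
\end{equation}

Given a trajectory $(\eta_{t})$, define the weights $K_{t}(x,y)$, $x,y\in\Lambda^{\ast}$, by $K_{0}(x,y)=\delta_{xy}$ and
\begin{equation}
\partial_{t}K_{t}(x,y)=D_{x}(\eta_{t})\Big(\sum_{z\in\Lambda^{\ast}}p_{zx}K_{t}(z,y)-K_{t}(x,y)\Big).\label{K}
\end{equation}
They depend only on the trajectory up to time $t$, and are bounded on bounded time intervals. They are non-negative because $D_{x}\geq0$. Below, $\E_{m}$ denotes the integral over trajectories with a finite initial measure $m$, not necessarily of mass one.

\begin{lemma}
\label{self}Let $\mu$ be an initial state with $\mu(g_{y})<\infty$ for all $y$. For every bounded $F$ and every $x\in\Lambda^{\ast}$
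\begin{equation}
\E_{\mu}\left[A_{x}F(\eta_{t})\right]=\sum_{y\in\Lambda^{\ast}}\E_{\mu^{y}}\left[K_{t}(x,y)F(\eta_{t})\right].\label{sa}
\end{equation}
\end{lemma}

\begin{proof}
Put $H_{y}(t,\xi)=\E_{\xi}[K_{t}(x,y)F(\eta_{t})]$. The matrix $K_{t}$ is the time-ordered exponential of the matrices $M_{wy}(\eta_{s})=D_{w}(\eta_{s})(p_{yw}-\delta_{yw})$, with the earlier times on the right. So the backward Feynman--Kac equation reads
\[
\partial_{t}H_{y}=LH_{y}+\sum_{w}(p_{yw}-\delta_{yw})D_{w}H_{w},\qquad H_{y}(0,\cdot)=\delta_{xy}F.
\]
Apply $A_{y}$ and sum over $y$. By (\ref{comm}), the function $u=\sum_{y}A_{y}H_{y}$ satisfies $\partial_{t}u=Lu$ and $u(0,\cdot)=A_{x}F$. Both $u$ and $Lu$ grow at most polynomially in the number of customers, and that number is bounded by its initial value plus a Poisson variable. Hence $s\mapsto\E_{\xi}u(t-s,\eta_{s})$ has zero derivative, and $u(t,\xi)=\E_{\xi}[A_{x}F(\eta_{t})]$. It remains to integrate over $\xi$.
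\end{proof}

\subsection{The second step: the weights flatten out}

Fix $T\geq1$. For a Lipschitz function $f\geq0$ on $[0,T]$ define its \textit{total rise}
\[
U(f)=f(0)+\int_{0}^{T}(f')_{+}\,dt.
\]
The functional $U$ is subadditive, and $\int_{0}^{T}|f'|\,dt\leq2U(f)$. Given a measurable function $D:[0,T]\rightarrow[0,1]$, let $Rf$ be the solution $h$ of
\[
h'=D\,(f-h),\qquad h(0)=0.
\]
The operator $R$ is linear and preserves positivity.

\begin{lemma}
\label{filter}For every $a\geq0$
\begin{equation}
U(Rf)\leq\left(1-(1+a)e^{-a}\right)U(f)+e^{-a}\int_{0}^{T}f\,dt.\label{loss}
\end{equation}
\end{lemma}

\begin{proof}
Consider first the indicator of an interval $\Delta$. The function $R\mathbf{1}_{\Delta}$ vanishes before $\Delta$, rises on $\Delta$ to the value $1-\exp(-\int_{\Delta}D)$, and does not increase afterwards. A concave function lies below its tangent at $a$, so
\begin{equation}
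U(R\mathbf{1}_{\Delta})\leq1-e^{-|\Delta|}\leq1-(1+a)e^{-a}+e^{-a}|\Delta|.\label{pulse}
\end{equation}
Now write $f=\int_{0}^{\infty}\sum_{\Delta}\mathbf{1}_{\Delta}\,dr$, where the sum is over the components $\Delta$ of the set $\{f>r\}$. By linearity $(Rf)'=\int_{0}^{\infty}\sum_{\Delta}(R\mathbf{1}_{\Delta})'\,dr$, and hence
\[
U(Rf)\leq\int_{0}^{\infty}\sum_{\Delta}U(R\mathbf{1}_{\Delta})\,dr.
\]
Each component either contains $0$ or begins with an upcrossing of the level $r$. By Banach's indicatrix formula, the number of components therefore integrates over $r$ to $U(f)$. Their total length integrates to $\int_{0}^{T}f\,dt$. So (\ref{loss}) follows from (\ref{pulse}).
\end{proof}

We say that the initial state $\mu$ is \textit{dominated} by $\lambda\in[0,\infty)^{\Lambda}$ if for all $x\in\Lambda$ and $t\geq0$
\begin{equation}
v_{x}+\sum_{y\in\Lambda}\lambda_{y}p_{yx}\leq\lambda_{x},\qquad\E_{\mu}\,g_{x}(\eta_{t})\leq\lambda_{x}.\label{dom}
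\end{equation}

\begin{lemma}
\label{flat}If $\mu$ is dominated by $\lambda$, then for every $x\in\Lambda$
\[
\frac{1}{T}\sum_{y\in\Lambda^{\ast}}\E_{\mu^{y}}\int_{0}^{T}\left|\partial_{t}K_{t}(x,y)\right|dt\leq\frac{4\lambda_{x}}{1+\log T}.
\]
\end{lemma}

\begin{proof}
Put $\lambda_{o}=1$ and
\[
W_{x}=\frac{1}{T}\sum_{y\in\Lambda^{\ast}}\E_{\mu^{y}}\,U\left(K_{\cdot}(x,y)\right),\qquad x\in\Lambda^{\ast}.
\]
Let $R_{x}$ be the operator $R$ built from $D(t)=D_{x}(\eta_{t})$. Equation (\ref{K}) says that
\[
K_{t}(x,y)=\delta_{xy}\exp\Big(-\int_{0}^{t}D_{x}(\eta_{s})\,ds\Big)+\sum_{z}p_{zx}\left(R_{x}K_{\cdot}(z,y)\right)(t).
\]
The first term has total rise $\delta_{xy}$, and the mass of $\mu^{x}$ is at most $\lambda_{x}$. To the other terms we apply Lemma \ref{filter}. The integrals which appear are controlled by (\ref{sa}) with $F=1$:
\[
\sum_{y}\E_{\mu^{y}}K_{t}(z,y)=\E_{\mu}\,g_{z}(\eta_{t})\leq\lambda_{z}.
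\]
Since $\sum_{z\in\Lambda^{\ast}}\lambda_{z}p_{zx}\leq\lambda_{x}$, we get for all $x\in\Lambda^{\ast}$ and $a\geq0$
\begin{equation}
W_{x}\leq\frac{\lambda_{x}}{T}+\left(1-(1+a)e^{-a}\right)\sum_{z}W_{z}p_{zx}+e^{-a}\lambda_{x}.\label{rec}
\end{equation}
The choice $a=0$ gives $W_{x}\leq2\lambda_{x}$. So there is a smallest finite $w$ such that $W_{x}\leq w\lambda_{x}$ for all $x\in\Lambda^{\ast}$. Now take $a=\log T$ in (\ref{rec}):
\[
w\leq\frac{2}{T}+\Big(1-\frac{1+\log T}{T}\Big)w.
\]
Thus $w\leq2/(1+\log T)$. The quantity to be estimated is at most $2W_{x}$.
\end{proof}

We draw two consequences. The first says that the state seen by a departing customer nearly follows the dynamics of the network. The second says that time averages hardly change if customers are pushed along their routes before the start.

\begin{lemma}
\label{two}Let $\mu$ be dominated by $\lambda$, and let $F$ be bounded.

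(i) For $x\in\Lambda$ and $0<s<T$
\[
\frac{1}{T}\int_{0}^{T-s}\left|\E_{\mu}[A_{x}S_{s}F(\eta_{t})]-\E_{\mu}[A_{x}F(\eta_{t+s})]\right|dt\leq\frac{4s\lambda_{x}\|F\|_{\infty}}{1+\log T}.
\]

(ii) Suppose $|\nabla_{x}F|\leq\beta_{x}D_{x}$ for all $x\in\Lambda$, with constants $\beta_{x}\geq0$. Put $G=\frac{1}{T}\int_{0}^{T}S_{t}F\,dt$. Then
\[
\sum_{y\in\Lambda}\mu^{y}\left(|J_{y}G|\right)\leq\frac{4\sum_{x}\beta_{x}\lambda_{x}}{1+\log T}.
\]
\end{lemma}

\begin{proof}
(i) By (\ref{sa}) and the Markov property, the difference under the integral equals
\[
\sum_{y}\E_{\mu^{y}}\left[\left(K_{t}(x,y)-K_{t+s}(x,y)\right)F(\eta_{t+s})\right].
\]
Since $\int_{0}^{T-s}|K_{t+s}-K_{t}|\,dt\leq s\int_{0}^{T}|\partial_{t}K_{t}|\,dt$, Lemma \ref{flat} gives the claim.

(ii) In terms of the extra customer of Section 2,
\[
\nabla_{z}S_{t}F(\xi)=\sum_{x\in\Lambda}\E_{\xi}\left[r_{t}(z,x)\nabla_{x}F(\eta_{t})\right].
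\]
Fix $y\in\Lambda$. Then $J_{y}S_{t}F(\xi)=\sum_{x}\E_{\xi}[\sigma_{t}(x)\nabla_{x}F(\eta_{t})]$, where $\sigma_{t}(x)=\sum_{z}(p_{yz}-\delta_{yz})r_{t}(z,x)$. By (\ref{r}),
\[
\partial_{t}\sigma_{t}(x)=\sum_{w\in\Lambda}\sigma_{t}(w)D_{w}(\eta_{t})(p_{wx}-\delta_{wx}),\qquad\sigma_{0}(x)=p_{yx}-\delta_{yx}.
\]
We have $K_{t}(o,y)=0$. So by (\ref{K}) the function $\sum_{w\in\Lambda}(p_{wx}-\delta_{wx})K_{t}(w,y)$ solves the same linear system, and must equal $\sigma_{t}(x)$. Using (\ref{K}) once more, we get $D_{x}(\eta_{t})\sigma_{t}(x)=\partial_{t}K_{t}(x,y)$. Therefore
\[
|J_{y}G(\xi)|\leq\frac{1}{T}\sum_{x}\beta_{x}\,\E_{\xi}\int_{0}^{T}|\partial_{t}K_{t}(x,y)|\,dt.
\]
Integrate against $\mu^{y}$, sum over $y$, and apply Lemma \ref{flat}.
\end{proof}

\subsection{The end of the proof of Theorem \ref{main}}

We return to the infinite network. We use the standard ergodic theory of a measurable Markov semigroup on a standard Borel space, see \cite{Dy}. Every invariant probability measure is a mixture of extremal ones. Under an extremal one, the time averages of an integrable function converge almost surely to its mean.

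Almost every extremal component of a stationary state with finite flows is again carried by $\Omega$ and has finite flows. So let $\mu$ be extremal, with finite flows $\lambda_{x}=\mu(g_{x})$. We will show that $\mu^{x}=\lambda_{x}\mu$ for all $x$. By (\ref{mecke}) and Lemma \ref{balance}, this means that $\lambda$ is admissible and $\mu=\nu_{\lambda}$. There is nothing to prove if $\lambda_{x}=0$, so we fix $x$ with $\lambda_{x}>0$ and put $\mu'=\mu^{x}/\lambda_{x}$.

\textbf{The state $\mu'$ is stationary.} By (\ref{traffic}) and the inequality $\eta_{t}^{\Lambda}\leq\eta_{t}$, the restriction of $\mu$ to any finite $\Lambda$ is dominated by $\lambda$. Let $F$ be bounded and local, that is, depending on finitely many nodes. As $\Lambda\uparrow V$, for every $t$ we have
\[
\E_{\mu}[A_{x}F(\eta_{t+s}^{\Lambda})]\rightarrow\mu^{x}(F),\qquad\E_{\mu}[A_{x}S_{s}^{\Lambda}F(\eta_{t}^{\Lambda})]\rightarrow\mu^{x}(S_{s}F).
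\]
Both follow from stationarity and dominated convergence. For the second, note that on $\{\eta_{t}(x)\geq1\}$ the evolution in $\Lambda$ of $\eta_{t}^{\Lambda}-e_{x}$ over a further time $s$ increases to the evolution of $\eta_{t}-e_{x}$. The latter is at most $\eta_{t+s}$, and so has finite coordinates. Lemma \ref{two}(i) now gives
\[
\frac{T-s}{T}\left|\mu^{x}(S_{s}F)-\mu^{x}(F)\right|\leq\frac{4s\lambda_{x}\|F\|_{\infty}}{1+\log T}.
\]
Letting $T\rightarrow\infty$, we get $\mu'S_{s}=\mu'$.

\textbf{The state $\mu'$ lies below $\mu$ and has the same flows.} Draw $\eta_{0}$ from the probability measure $g_{x}\mu/\lambda_{x}$, put $\eta_{0}'=\eta_{0}-e_{x}$, and run both with the same Poisson points. Then $\eta_{t}'\leq\eta_{t}$, and $\eta_{t}'$ has the law $\mu'$ at all times. The law of $\eta_{0}$ is absolutely continuous with respect to $\mu$, so the time averages along $\eta_{t}$ converge almost surely to the $\mu$-means. Hence $\mu'(F)\leq\mu(F)$ for every bounded increasing $F$. In particular, $\mu'$ has finite flows, with $\mu'(g_{y})\leq\lambda_{y}$.

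The bound (\ref{extra}) passes to the infinite network by Fatou's lemma. Another use of Fatou's lemma, together with (\ref{null}), gives
\begin{align*}
\lambda_{y}&\leq\liminf_{T\rightarrow\infty}\frac{1}{T}\int_{0}^{T}\E\,g_{y}(\eta_{t})\,dt\\
&\leq\mu'(g_{y})+\lim_{T\rightarrow\infty}\frac{1}{T}\int_{0}^{T}q_{t}(x,y)\,dt=\mu'(g_{y}).
\end{align*}

\textbf{The two states coincide.} By Strassen's theorem on stochastic order there are random configurations $\zeta'\leq\zeta$ with the laws $\mu'$ and $\mu$. The flows are equal and finite, so almost surely $g_{y}(\zeta')=g_{y}(\zeta)$ for all $y$. Then also $I_{y}(\zeta')=I_{y}(\zeta)$ for all $y$.

We claim that the events $\{\zeta(y)=n\}$ and $\{\zeta'(y)=n\}$ coincide almost surely. For $n=0$ this is true because $g_{y}$ vanishes only at $0$. Suppose it is true for $0,\dots,n$. Since $\zeta'\leq\zeta$, it follows that $\{\zeta(y)=n+1\}\subset\{\zeta'(y)=n+1\}$. By (\ref{bal}), applied to $\mu$ and to $\mu'$, these two events have the same probability. This proves the claim, and so $\mu'=\mu$.

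We have shown that every stationary state with finite flows is a mixture of the states $\nu_{\lambda}$. If $\nu_{\lambda}=\int\nu_{\kappa}\,\pi(d\kappa)$, then integrating $A_{x}1$ and $A_{x}A_{x}1$ gives $\int\kappa_{x}\,d\pi=\lambda_{x}$ and $\int\kappa_{x}^{2}\,d\pi=\lambda_{x}^{2}$. So $\pi=\delta_{\lambda}$, and $\nu_{\lambda}$ is extremal. Finally, for any mixture the measure $\pi$ is the joint law of the limits of the time averages of the $g_{x}(\eta_{t})$, and hence it is unique. $\blacksquare$

\section{PH for arbitrary initial states}

Here we prove Theorem \ref{most}.

\textbf{Locality.} Call a Poisson point $(t,u)$ at $y$ \textit{active} if $u<g_{y}(\infty)$. To find $\eta_{t}(x)$, go backward in time from the set $\{x\}$, adding a node $y$ whenever an active point at $y$ is directed to a node already in the set. By (\ref{cap}) the size of the set is dominated by a Yule process of rate $b$. So $\eta_{t}(x)$ is determined by finitely many initial values and finitely many Poisson points.

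This has three consequences. First, finite queues stay finite and infinite queues stay infinite. Second, a sufficiently long queue accepts all its active points in $[0,t]$, as an infinite one does. Hence $\eta_{t}$ is almost surely a continuous function of $\eta_{0}\in\bar{\Omega}$, and $S_{t}$ is a Feller semigroup. Third, the set just explored lies with high probability in a fixed finite set, on which the data of $\mathcal{N}_{j}$ and $\mathcal{N}$ eventually agree. Therefore
\begin{equation}
\sup_{m}\ \mathrm{dist}\left(mS_{s}^{j},mS_{s}\right)\rightarrow0\quad\text{for every }s,\label{loc}
\end{equation}
where the supremum is over the states of $\mathcal{N}_{j}$.

\textbf{The set $\ell$ is the set of all invariant measures on $\bar{\Omega}$.} The set $Z$ of infinite queues does not change in time, so under an extremal invariant measure it is deterministic. The nodes of $V\setminus Z$ form a Jackson network with the external rates $v_{x}+\sum_{y\in Z}g_{y}(\infty)p_{yx}$. This network has finite capacities and satisfies (\ref{g}) and (\ref{null}). Theorem \ref{main} and Appendix I, applied to it, give the claim.

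\textbf{Two copies.} Let $Q$ be a limit point of the measures
\[
\frac{1}{T_{j}}\int_{0}^{T_{j}}\delta_{\mu_{j}S_{t}^{j}}\,dt
\]
on the compact space of states. It suffices to show that $Q(\ell)=1$. By (\ref{loc}) and the Feller property, $Q$ is invariant under each map $m\mapsto mS_{s}$. Hence
\[
\Gamma=\int m\otimes m\ Q(dm)
\]
is invariant for the network made of two disjoint copies of $\mathcal{N}$. That network satisfies all our assumptions. So $\Gamma$ is a mixture of states $\nu_{\lambda}\otimes\nu_{\kappa}$ with both factors invariant. It follows that $\Gamma$ is preserved also when only one of the copies is run. For continuous $F$ we conclude that
\begin{align*}
\int\left(m(S_{s}F)-m(F)\right)^{2}Q(dm)&=\Gamma(S_{s}F\otimes S_{s}F)-2\Gamma(S_{s}F\otimes F)\\
&\quad+\Gamma(F\otimes F)=0.
\end{align*}
Take rational $s$ and a countable dense family of $F$. We see that $Q$-almost every $m$ is invariant, and so lies in $\ell$. $\blacksquare$

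\section{Full PH on the lattice}

Here we prove Theorem \ref{full}. The idea is to steer the initial configuration toward a sample of the product state by running only some of the servers. By Lemma \ref{two}(ii), this intervention is invisible in the long run.

We start with standard facts about the coupling, cf. \cite{L1,A}. Let the initial law be translation-invariant, with finite density $\rho$. Since $g(n)\leq n$, Gronwall's inequality gives $\E\,\eta_{t}^{\Lambda}(x)\leq\rho e^{t}$. So in the infinite network the number of jumps at a node in a finite time is integrable, and the process obeys the rules of Section 2.A. The mean inflow equals the mean outflow, and the density is conserved.

Let two such processes $\eta_{t},\xi_{t}$ have a jointly translation-invariant initial law and use the same points. Their discrepancies are never created. They move, and opposite ones cancel when they meet. Hence $\E(\eta_{t}(0)-\xi_{t}(0))_{\pm}$ do not increase, and
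\begin{equation}
\E|\eta_{t}(0)-\xi_{t}(0)|=\E|\eta_{0}(0)-\xi_{0}(0)|-2\int_{0}^{t}\E\,C(\eta_{s},\xi_{s})\,ds,\label{contr}
\end{equation}
where the rate of cancellations at the origin is
\[
C(\eta,\xi)=\sum_{y}p_{y0}\,|g_{y}(\eta)-g_{y}(\xi)|\ \mathbf{1}\{(\eta(y)-\xi(y))(\eta(0)-\xi(0))<0\}.
\]
Take $\xi_{0}$ independent of $\eta_{0}$, with the law $\nu_{c}$, and let $c\uparrow g(\infty)$. Then $\E(\eta_{t}(0)-\xi_{t}(0))_{+}$ becomes small uniformly in $t$, while the law of $\xi_{t}(0)$ does not depend on $t$. So the variables $\eta_{t}(0)$, $t\geq0$, are uniformly integrable.

From now on $\eta_{0}$ has the law $\mu$, $c=c(\rho)$, and $\xi_{0}$ is an independent sample of $\nu_{c}$.

\subsection{Steering}

Given $\xi_{0}$, let $\zeta_{s}$ be the network started from $\eta_{0}$ in which the node $y$ has the service rates $n\mapsto g((n-\xi_{0}(y))_{+})$. These rates are non-decreasing and at most $g(n)$. So the construction of Section 2 applies, and the density $\rho$ is conserved. Only the customers in excess of the fixed target $\xi_{0}$ move. This is a version of the particle--hole model of \cite{CRS}.

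\begin{lemma}
\label{steer}$\E|\zeta_{s}(0)-\xi_{0}(0)|\rightarrow0$ as $s\rightarrow\infty$.
\end{lemma}

\begin{proof}
The positive and negative parts of $\zeta_{s}(0)-\xi_{0}(0)$ have equal means, so it suffices to treat one of them. Let $X$ be the set of nodes which complete infinitely many services. If $y\in X$ and $p(z)>0$, then almost surely $y+z$ receives infinitely many customers, and so $y+z\in X$. The events $\{y\in X\}$ and $\{y+z\in X\}$ have equal probabilities, so they coincide almost surely. Since the support of $p$ generates $\Z^{d}$, the set $X$ is either empty or everything. The ergodic field $\eta_{0}$, together with the independent i.i.d. field formed by $\xi_{0}$ and the Poisson points, is ergodic. So one of the two alternatives has probability one.

Suppose $X=\Z^{d}$. From the first service at the origin onward we have $\zeta_{s}(0)\geq\xi_{0}(0)$. The negative part is at most $\xi_{0}(0)$, so its mean tends to zero.

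Suppose $X=\varnothing$. A positive excess at the origin persists until a service is completed there, and that happens at rate at least $g(1)$. So the excess $(\zeta_{s}(0)-\xi_{0}(0))_{+}$ is eventually zero. The field of excesses evolves as the original network does, except that some customers are absorbed on arrival. By monotonicity it is at most $\eta_{s}$, when the same points are used. Hence the excess is uniformly integrable, and its mean tends to zero.
\end{proof}

For a cube $B\subset\Z^{d}$ put
\[
F_{B}(\eta)=\min\Big\{1,\ \Big|\frac{1}{|B|}\sum_{x\in B}g_{x}(\eta)-c\Big|\Big\}.
\]
By the law of large numbers, $\nu_{c}(F_{B})\rightarrow0$ as $B\uparrow\Z^{d}$.

\begin{lemma}
\label{flow}$\displaystyle\lim_{T\rightarrow\infty}\frac{1}{T}\int_{0}^{T}\E\,F_{B}(\eta_{t})\,dt=\nu_{c}(F_{B})$.
\end{lemma}

\begin{proof}
Put $G=\frac{1}{T}\int_{0}^{T}S_{t}F_{B}\,dt$. For a finite $\Lambda\supset B$ define $G^{\Lambda}$ in the same way from $S_{t}^{\Lambda}$, and let $\zeta_{s}^{\Lambda}$ be the steered network in $\Lambda$. Its service rates do not exceed the original ones, so
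\[
\Big|\frac{d}{ds}\E\,G^{\Lambda}(\zeta_{s}^{\Lambda})\Big|\leq\sum_{y\in\Lambda}\E\left[g_{y}(\zeta_{s}^{\Lambda})\,|J_{y}G^{\Lambda}|(\zeta_{s}^{\Lambda}-e_{y})\right].
\]
Consider the law of $\zeta_{s}^{\Lambda}$ as an initial state for the original network in $\Lambda$. It is dominated by the constant $\lambda\equiv\rho$. Indeed, the column sums of $P$ equal $1$, $g(n)\leq n$, and $\zeta_{s}^{\Lambda}\leq\zeta_{s}$, where $\zeta_{s}$ is translation-invariant with density $\rho$. Lemma \ref{two}(ii) applies to $F_{B}$ with $\beta_{x}=\mathbf{1}_{B}(x)/|B|$, and bounds the right-hand side by $4\rho/(1+\log T)$. Integrating in $s$ and letting $\Lambda\uparrow\Z^{d}$, we get
\[
|\E\,G(\eta_{0})-\E\,G(\zeta_{s})|\leq\frac{4\rho s}{1+\log T}.
\]
Next, $|F_{B}(\eta)-F_{B}(\xi)|\leq|B|^{-1}\sum_{x\in B}|\eta(x)-\xi(x)|$. So (\ref{contr}), applied to the initial pair $(\zeta_{s},\xi_{0})$, gives
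\[
|\E\,G(\zeta_{s})-\E\,G(\xi_{0})|\leq\E|\zeta_{s}(0)-\xi_{0}(0)|.
\]
Finally, $\E\,G(\xi_{0})=\nu_{c}(F_{B})$. Let $T\rightarrow\infty$ and then $s\rightarrow\infty$, and use Lemma \ref{steer}.
\end{proof}

\subsection{The end of the proof of Theorem \ref{full}}

What remains is the ordering argument of \cite{L1,A}. Run $\eta_{t}$ and $\xi_{t}$ with the same points. Let $\Pi$ be a limit point of the laws of $(\eta_{t},\xi_{t})$ averaged over $t\in[0,T]$, as $T\rightarrow\infty$. It is a translation-invariant measure on $\Omega\times\Omega$. By (\ref{contr}) and Fatou's lemma, $\Pi(C)=0$.

By uniform integrability, $\Pi(\tilde{L}\Psi)=0$ for every bounded local $\Psi$, where $\tilde{L}$ is the generator of the pair. Take for $\Psi$ the indicator of a pattern on a finite box. We see that a pattern of probability zero receives no flux. So if a pattern has positive $\Pi$-probability, then so has every pattern obtained from it by jumps of positive rate inside the box.

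Suppose $\eta(y)\neq\xi(y)$. Joint jumps from $y$, which leave $\eta-\xi$ unchanged, can empty the shorter of the two queues. After that $g_{y}(\eta)\neq g_{y}(\xi)$, and one discrepancy can jump to any $y+z$ with $p(z)>0$. Thus a discrepancy can be led along any route, up to the step where it would be cancelled.

Any two nodes have routes to a common node, because their difference is a difference of two sums of elements of the support of $p$. If discrepancies of both signs were present, we could lead first one and then the other toward such a node. We would reach a pattern with a positive rate of cancellation, contrary to $\Pi(C)=0$. Therefore $\Pi$-almost surely $\eta\leq\xi$ or $\eta\geq\xi$, and so
\[
\frac{1}{|B|}\sum_{x\in B}|g_{x}(\eta)-g_{x}(\xi)|=\Big|\frac{1}{|B|}\sum_{x\in B}g_{x}(\eta)-\frac{1}{|B|}\sum_{x\in B}g_{x}(\xi)\Big|.
\]
As $B\uparrow\Z^{d}$, both averages on the right tend to $c$ in $\Pi$-probability. For the first this is Lemma \ref{flow}, and the second marginal of $\Pi$ is $\nu_{c}$. By the spatial ergodic theorem, $g_{0}(\eta)=g_{0}(\xi)$ almost surely. But we have seen that a discrepancy at the origin leads to a pattern with $g_{0}(\eta)\neq g_{0}(\xi)$. Hence $\Pi\{\eta=\xi\}=1$.

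The function $\E|\eta_{t}(0)-\xi_{t}(0)|$ is non-increasing, and by uniform integrability its limit is $\Pi(|\eta(0)-\xi(0)|)=0$. Since $\xi_{t}$ has the law $\nu_{c}$, the theorem follows. $\blacksquare$

\section{Appendix I. Stationarity of the product states}

Let $\lambda$ be admissible, and start $\eta^{\Lambda}$ from $\nu_{\lambda}$. Let $\theta_{t}^{\Lambda}\geq\eta_{t}^{\Lambda}$ be the same finite network with additional Poisson inputs of rates $\sum_{y\notin\Lambda}\lambda_{y}p_{yx}$. The restriction of $\lambda$ solves its traffic equation, so by Jackson's theorem \cite{J} the law of $\theta_{t}^{\Lambda}$ is the restriction of $\nu_{\lambda}$ for all $t$.

Put $\varepsilon_{y}^{\Lambda}(t)=\lambda_{y}-\E\,g_{y}(\eta_{t}^{\Lambda})\in[0,\lambda_{y}]$, which equals $\lambda_{y}$ outside $\Lambda$. For $x\in\Lambda$, condition (\ref{g}) and a comparison of the inflows give
\[
\varepsilon_{x}^{\Lambda}(t)\leq\E\left[\theta_{t}^{\Lambda}(x)-\eta_{t}^{\Lambda}(x)\right]\leq\int_{0}^{t}\sum_{y\in V}\varepsilon_{y}^{\Lambda}(s)p_{yx}\,ds.
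\]
As $\Lambda\uparrow V$, the functions $\varepsilon^{\Lambda}$ decrease to a limit $\varepsilon$ with $\varepsilon(t)\leq\int_{0}^{t}\varepsilon(s)P\,ds$. Since $\varepsilon\leq\lambda$ and $\lambda P\leq\lambda$, iteration gives $\varepsilon(t)\leq\lambda t^{n}/n!$ for all $n$. So $\varepsilon=0$, and the middle term above tends to zero. Thus $\eta_{t}$ has the law $\nu_{\lambda}$.

\section{Appendix II. Two examples}

\textbf{Fast servers can carry correlations from infinity.} The common bound on the increments in (\ref{g}) cannot be dropped from Theorem \ref{main}. Take $V=\{1,2,\dots\}$, $v=0$, $p_{n+1,n}=1$ and $g_{n}(k)=nk$. The customers move independently and exit from the node $1$. Let $E_{k,i}$ be independent exponential variables of mean one, and let $\theta$ be independent of them and uniform on $[0,1]$. Let the customer $k\in\Z$ leave the node $n$ at the moment
\[
k+\theta-\sum_{i<n}\frac{1}{i}+\sum_{i\geq n}\frac{E_{k,i}-1}{i}.
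\]
The series converges, these moments tend to $-\infty$ as $n\rightarrow\infty$, and the stay at $n$ lasts $E_{k,n}/n$. So we get a stationary state with all flows equal to $1$. Its exit flow is a lattice with independent integrable displacements, and the number of exits in $[0,t]$ has bounded variance. In a mixture of product states with mean flow $1$ the exit flow is a mixed Poisson process, and this variance is at least $t$.

\textbf{Eternal transience on the lattice.} In Theorem \ref{most} the set $\ell$ cannot be replaced by one of its points. Take a lattice network with bounded $g$, fix $0<c<g(\infty)$, and put $a_{T}(\eta)=\frac{1}{T}\int_{0}^{T}S_{t}g_{0}(\eta)\,dt$. Consider any pattern on a finite box. If it is extended by zeros, then $a_{T}\rightarrow0$, by (\ref{extra}) applied to one customer at a time. If it is extended by a $\nu_{c}$-typical configuration, then $a_{T}\rightarrow c$, because $\nu_{c}$ is extremal and gives the pattern positive probability.

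For each $T$ the function $a_{T}$ is continuous on $\bar{\Omega}$, so its value is fixed to any precision by the pattern on a larger box. Alternating the two extensions, we obtain a configuration with $\liminf a_{T}=0$ and $\limsup a_{T}\geq c$. Its trajectory is close to $\ell$ at most times and has no limit. This is the lattice counterpart of the phenomenon found in \cite{RS2}.

\end{document}
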